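\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\ZZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\eps{\varepsilon}
\def\cc{\curvearrowright}

\begin{document}
\title{Ergodic theorems for word-metric balls\\ in Kazhdan groups and non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every infinite countable group with property (T) has a finite generating set whose ball averages satisfy the strong $L^2$ maximal inequality in all probability measure preserving actions, and converge to the space average almost everywhere, exponentially fast, in all weakly mixing actions. If the group has no non-trivial finite-dimensional unitary representation, this is a pointwise ergodic theorem for all of its actions. We also prove that every finitely generated non-amenable group has a word metric whose Hardy--Littlewood maximal operator is bounded on $\ell^p$ for every $p>1$, and whose balls satisfy the pointwise ergodic theorem in every tempered action.

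No geometric assumption is made on the group. We use generating sets with an almost optimal spectral gap. Their gap in the regular representation forces the balls to grow almost freely, and their gap in the action then outweighs the loss in comparing a ball with a convolution power.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background: the ball averaging problem}

Let $\Gamma$ be a group with a finite symmetric generating set $A$ containing the identity $e$. The ball of radius $n$ in the word metric is $B_n=A^n$, with $B_0=\{e\}$, and the sphere is $S_n=B_n\setminus B_{n-1}$. We write $\beta_n$ and $\sigma_n$ for the uniform probability measures on these sets. Given a p.m.p. (probability measure preserving) action $\Gamma\cc(X,m)$ on a standard probability space, a finitely supported function $\omega$ on $\Gamma$ acts on $L^1(X)$ by
$$\omega f(x)=\sum_{g\in\Gamma}\omega(g)f(g^{-1}x).$$
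Let $\cI$ denote the $\sigma$-algebra of invariant sets.

\begin{defn}
A sequence $\{\alpha_n\}$ of probability measures on $\Gamma$ is \emph{pointwise ergodic in $L^p$} if $\alpha_nf\to\EE[f|\cI]$ a.e., for every p.m.p. action and every $f\in L^p(X)$.
\end{defn}

For $\Gamma=\ZZ$, Birkhoff's theorem says that $\{\beta_n\}$ is pointwise ergodic in $L^1$. The \emph{ball averaging problem} asks what remains of this theorem, and of the maximal inequality behind it, for other groups. It goes back to Arnol'd and Krylov \cite{AK63}, and is a central theme of Nevo's survey \cite{Ne06}.

\subsubsection{Amenable groups}
For groups of polynomial growth the answer is positive in $L^1$, by work of Tessera \cite{Te07} and Breuillard \cite{Br14}. Lindenstrauss \cite{Li01} found pointwise ergodic sequences of sets in every amenable group, but these need not be word balls. Word balls can behave badly: Fujiwara \cite{Fu26} has shown that the Hardy--Littlewood maximal inequality fails for certain word metrics on the lamplighter group and on solvable Baumslag--Solitar groups.

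\subsubsection{Non-amenable groups}
The known theorems rely on special structure. Spherical averages of even radius converge for free groups with free generators, in $L^p$ for $p>1$ \cite{NS94} and in $L\log L$ \cite{Bu02}, though not in $L^1$ \cite{Tao15}. Convergence in $L\log L$ extends to many Fuchsian groups with their side-pairing generators \cite{BKS23}. For hyperbolic groups there are maximal inequalities and Ces\`aro convergence theorems \cite{FN98,BKK12,BN15}. Exponentially fast convergence is known for semisimple groups and their lattices \cite{MNS00,GN10}, for balls defined by a norm or a Riemannian metric on the ambient group.

A method for general groups was introduced by Bowen and Nevo \cite{BN13}. It produces pointwise ergodic families from a weakly mixing amenable action of stable type $III_1$, and Vaes and Wahl \cite{VW18} later showed that every countably infinite group has such an action. The resulting averages are weighted, and \cite[\S4.4]{BN13} raises the problem of treating prescribed families such as uniform measures on balls. We know of no earlier ergodic theorem for word balls that applies to an arbitrary Kazhdan group or an arbitrary non-amenable group.

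\subsection{From convolution powers to word balls}

Let $u$ be the uniform measure on $A$. The convolution power $u^{*n}$ counts words, and spectral theory controls it. The measure $\beta_n$ counts distinct group elements, so it depends on all the relations of $\Gamma$, about which we know nothing.

We use just one inequality between the two. If each ball is at least $|A|/K$ times as large as the previous one, then
\begin{equation}\label{eq:idea}
\beta_n\le K\,\beta_{n-1}*u .
\end{equation}
The loss $K$ can itself be bounded spectrally. Suppose that $u$ has norm at most $|A|^{-\theta}$, both in the regular representation and on the mean zero functions of an action. The first bound gives \eqref{eq:idea} with $K=|A|^{1-2\theta}$. The second beats this loss as soon as $\theta>1/3$.

The optimal exponent is $\theta=1/2$. The operator amplification theorem of Jeronimo, Mittal, Roy and Wigderson \cite{JMRW22} turns any spectral gap into one with exponent arbitrarily close to $1/2$, by passing to a sparse collection of long words. We take these words as generators.

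Since \eqref{eq:idea} is only an inequality between measures, it has to be applied to non-negative functions. For norm estimates we apply it to squares of matrix coefficients, in the spirit of spectral transfer \cite{Ne98}. For the maximal inequality we apply it one step at a time, subtracting the mean and taking the positive part after each step.

\subsection{Statement of the main results}

Throughout, $\{\alpha_n\}$ denotes either of the sequences $\{\beta_n\}$ and $\{\sigma_n\}$. The terminology is recalled after the statements.

\begin{thm}[Kazhdan groups]\label{thm:T}
Let $\Gamma$ be an infinite countable group with property (T), and let $1<q\le2$ and $0<\eps<1/4$. There are a finite symmetric generating set of $\Gamma$ and a constant $C$ with the following properties.
\begin{enumerate}
\item For every p.m.p. action, every $p\ge q$ and every $f\in L^p(X)$,
$$\Big\|\sup_{n\ge1}\alpha_n|f|\Big\|_p\le C\|f\|_p .$$
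\item Let $\cK$ be the Kronecker factor of a p.m.p. action, and put $f^\circ=f-\EE[f|\cK]$. Then
$$\|\alpha_nf^\circ\|_2\le 2|B_n|^{-1/4+\eps}\|f\|_2\qquad\text{for } f\in L^2(X).$$
If $f\in L\log L(X)$, then $\alpha_nf^\circ\to0$ a.e. If $f\in L^p(X)$ with $1<p<\infty$, then $|B_n|^{\theta}\alpha_nf^\circ\to0$ a.e. for every $\theta<(\frac12-2\eps)\min\{\frac1p,1-\frac1p\}$.
\item Every sequence of radii tending to infinity has a subsequence along which $\alpha_nf$ converges a.e., for every p.m.p. action and every $f\in L^q(X)$. The full sequence $\{\alpha_n\}$ is pointwise ergodic in $L^q$ if and only if $\rho(\alpha_n)\to0$ for every non-trivial irreducible finite-dimensional unitary representation $\rho$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:T}
For this generating set, $\alpha_nf\to\int f\,dm$ a.e. in every weakly mixing action and for every $f\in L\log L(X)$. The convergence is exponentially fast if $f\in L^p(X)$ for some $p>1$.

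If $\Gamma$ has no non-trivial finite-dimensional unitary representation, for example if $\Gamma$ is simple, then the same holds in every p.m.p. action, with limit $\EE[f|\cI]$.
\end{cor}

Infinite simple Kazhdan groups include many Kac--Moody lattices \cite{CR09}.

\begin{thm}[Non-amenable groups]\label{thm:NA}
Let $\Gamma$ be a finitely generated non-amenable group and let $0<\eps<1/4$. There is a finite symmetric generating set of $\Gamma$ with the following properties.
\begin{enumerate}
\item The regular representation $\lambda$ satisfies $\|\lambda(\alpha_n)\|\le2|B_n|^{-1/2+\eps}$.
\item The Hardy--Littlewood operator $f\mapsto\sup_n\alpha_n*|f|$ is bounded on $\ell^p(\Gamma)$ for every $p>1$.
\item In every tempered p.m.p. action, $\alpha_nf\to\int f\,dm$ a.e. for every $f\in L\log L(X)$. The convergence is exponentially fast if $f\in L^p(X)$ for some $p>1$.
\end{enumerate}
\end{thm}

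The \emph{Kronecker factor} $\cK$ is the invariant $\sigma$-algebra for which $L^2(X,\cK)$ is the closed span of the finite-dimensional invariant subspaces of $L^2(X)$. The action is \emph{weakly mixing} when $\cK$ is trivial. We write $\pi_X^0$ for the Koopman representation on the orthogonal complement of the invariant functions. An ergodic action is \emph{tempered} if $\pi^0_X$ is weakly contained in $\lambda$. Bernoulli shifts are examples.

For a unitary representation $\pi$ we write $\pi(\omega)=\sum_g\omega(g)\pi(g)$. A class $\cC$ of unitary representations has a \emph{uniform spectral gap} if there are a finite set $S\subset\Gamma$ and a number $0<\kappa<1$ such that the uniform measure $u_S$ on $S$ satisfies $\|\pi(u_S)\|\le\kappa$ for all $\pi\in\cC$. Both theorems are deduced from the following one.

\begin{thm}\label{thm:gen}
Let $\Gamma$ be a finitely generated non-amenable group, let $\cC$ be a class with a uniform spectral gap, and let $1<q\le2$ and $0<\eps<1/4$. There are a finite symmetric generating set and a constant $C$ such that $|B_n|\ge2^n$ and the following hold.
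\begin{enumerate}
\item $\|\lambda(\alpha_n)\|\le2|B_n|^{-1/2+\eps}$.
\item If $\pi\otimes\bar\pi\in\cC$, then $\|\pi(\alpha_n)\|\le2|B_n|^{-1/4+\eps}$.
\item If $\pi^0_X\in\cC$, then $\|\sup_n\alpha_n|f|\|_p\le C\|f\|_p$ for all $p\ge q$ and $f\in L^p(X)$.
\item If $\pi^0_X\in\cC$ and the action is ergodic, then for $f\in L^q(X)$ and $m(E)>0$ we have, almost everywhere,
$$\limsup_{n\to\infty}\alpha_n|f|\le C\|f\|_q\qquad\text{and}\qquad\liminf_{n\to\infty}\beta_n1_E>0 .$$
\end{enumerate}
The generating set can be chosen to contain any given finite set.
\end{thm}

\subsection{About the hypotheses}

The generating set has to be chosen. In \S\ref{sec:example} we give a word metric on a Kazhdan group for which even the mean ergodic theorem fails in a weakly mixing action.

The hypotheses on the group are necessary for the norm estimates. If $\Gamma$ is amenable, then $\|\lambda(\alpha_n)\|=1$. If $\Gamma$ lacks property (T), then it has a weakly mixing action with $\|\pi^0_X(\alpha_n)\|=1$ for all $n$, by the Connes--Weiss theorem (see \cite[\S6.3]{BHV08}). The exponent $1/2$ in Theorem \ref{thm:NA} is optimal, because $\|\lambda(\beta_n)\|\ge\|\beta_n\|_2=|B_n|^{-1/2}$.

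Several questions are left open. We do not identify the limit on the Kronecker factor. Thus, for a Kazhdan group with non-trivial finite-dimensional representations, Theorem \ref{thm:T} reduces the pointwise ergodic theorem to equidistribution in compact groups, but does not prove that equidistribution. We prove nothing in $L^1$, and nothing about actions without a spectral gap.

\subsection{Organization of the paper}

In \S\ref{sec:sets} we construct the generating sets, and in \S\ref{sec:balls} we compare their balls with convolution powers. In \S\ref{sec:max} we prove the maximal inequality and complete the proof of Theorem \ref{thm:gen}. In \S\ref{sec:ergodic} we deduce Theorems \ref{thm:T} and \ref{thm:NA}.

\section{Generating sets with an almost optimal spectral gap}\label{sec:sets}

\subsection{Statement}

It is convenient to let generators have multiplicities. A function $\omega$ on $\Gamma$ is \emph{symmetric} if it equals $\check\omega$, where $\check\omega(g)=\omega(g^{-1})$.

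\begin{prop}\label{prop:amp}
Let $\Gamma$ be finitely generated and let $\cC$ have a uniform spectral gap. Let $S_0\subset\Gamma$ be finite, and let $\delta>0$ and $M_0>0$. There is a finitely supported symmetric function $w:\Gamma\to\ZZ_{\ge0}$ whose support generates $\Gamma$ and contains $S_0\cup\{e\}$, whose total mass $M=\sum_gw(g)$ is at least $M_0$, and which satisfies
$$\|\pi(w)\|\le M^{1/2+\delta}\qquad\text{for all }\pi\in\cC.$$
\end{prop}

This is in substance the amplification theorem of \cite{JMRW22}, which builds on work of Ben-Aroya and Ta-Shma \cite{BT11} and of Ta-Shma \cite{Ta17}. For the regular representation, a power saving with a small exponent was obtained earlier by Thom \cite{Th15}. We do not need an efficient construction, so a stripped-down form of the walk used in \cite{BT11,Ta17,JMRW22} suffices, and we give the whole proof.

\subsection{Words produced by a shift register}

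We start with the abelian case of the Alon--Roichman theorem \cite{AR94}.

\begin{lem}\label{lem:bias}
Let $Y$ be a finite abelian group, let $0<\eta<1$, and let $D>4\eta^{-2}\log(4|Y|)$ be an integer. There are $h_1,\dots,h_D\in Y$ such that $|D^{-1}\sum_i\chi(h_i)|\le\eta$ for every non-trivial character $\chi$ of $Y$.
\end{lem}

\begin{proof}
Choose the $h_i$ independently and uniformly. For non-trivial $\chi$, the real and imaginary parts of $\chi(h_i)$ have mean zero and lie in $[-1,1]$. By Hoeffding's inequality, each of their two averages exceeds $\eta/\sqrt2$ in absolute value with probability at most $2e^{-D\eta^2/4}$. The total probability of failure is at most $4|Y|e^{-D\eta^2/4}<1$.
\end{proof}

Let $S$ and $\kappa$ witness the uniform spectral gap of $\cC$. Fix integers $s\ge2$ and $k\ge1$, and put
$$\eta=\kappa^k,\qquad N=|S|^k,\qquad Y=(\ZZ/N\ZZ)^s,\qquad D=\lfloor4\eta^{-2}\log(4N^s)\rfloor+1 .$$
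Label the $k$-tuples of elements of $S$ by $\ZZ/N\ZZ$, and let $a(j)\in\Gamma$ be the product of the tuple with label $j$. For $\pi\in\cC$ the operator
$$T=\frac1N\sum_j\pi(a(j))=\pi(u_S)^k$$
has norm at most $\eta$. Take $h_1,\dots,h_D\in Y$ from Lemma \ref{lem:bias}, and let $\tau(y_1,\dots,y_s)=(y_2,\dots,y_s,y_1)$ be the cyclic shift of $Y$.

For $t\ge1$, a \emph{seed} is a point $y\in Y$ together with indices $i_1,\dots,i_{t-1}\in\{1,\dots,D\}$. It determines a sequence of states
$$y^{(1)}=y,\qquad y^{(r+1)}=\tau y^{(r)}+h_{i_r},$$
and a group element
$$a(y^{(1)}_1)\,a(y^{(2)}_1)\cdots a(y^{(t)}_1),$$
read off from the first coordinates of the states. Let $\omega_t(g)$ be the number of seeds that produce $g$. The total mass of $\omega_t$ is $N^sD^{t-1}$.

\begin{lem}\label{lem:register}
For $\pi\in\cC$, the operator $m_t=(N^sD^{t-1})^{-1}\pi(\omega_t)$ satisfies
$$\|m_t\|\le2^{t-1}\eta^{(1-1/s)t}.$$
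\end{lem}

\begin{proof}
Suppose first that $t\le s$, and fix the indices $i_r$. Then $y^{(r)}_1$ is $y_r$ plus a constant. So for uniform $y$ the labels $y^{(1)}_1,\dots,y^{(t)}_1$ are independent and uniform. Hence
\begin{equation}\label{eq:short}
m_t=T^t\qquad(1\le t\le s).
\end{equation}

Let $\cH$ be the Hilbert space of $\pi$, and give $Y$ the uniform probability measure. On $L^2(Y;\cH)$ define
$$(U\phi)(y)=\pi(a(y_1))\,\phi(\tau y),\qquad(V\phi)(y)=\frac1D\sum_{i=1}^D\phi(y+h_i).$$
Let $P$ be the orthogonal projection onto the constant functions, which we identify with $\cH$. The operator $U$ is unitary. Expanding in characters of $Y$ and using Lemma \ref{lem:bias}, we see that $R=V-P$ has norm at most $\eta$. By the definition of the states, $m_t=PU(VU)^{t-1}P$.

Substitute $V=P+R$, and cut each resulting product at the occurrences of $P$. This gives
\begin{equation}\label{eq:comp}
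m_t=\sum_{j_1+\dots+j_r=t}b_{j_1}\cdots b_{j_r},\qquad\text{where } b_j=PU(RU)^{j-1}P.
\end{equation}
The sum runs over the $2^{t-1}$ ways of writing $t$ as an ordered sum of positive integers.

We have $b_1=T$. We claim that $b_t=0$ for $2\le t\le s$. By induction, the only terms of \eqref{eq:comp} that can be non-zero for such $t$ are $b_1^t$ and $b_t$. So $m_t=T^t+b_t$, and \eqref{eq:short} proves the claim.

For $j>s$ we have $\|b_j\|\le\eta^{j-1}\le\eta^{(1-1/s)j}$. Since $\|b_1\|\le\eta$, the bound $\|b_j\|\le\eta^{(1-1/s)j}$ holds for every $j\ge1$. The lemma now follows from \eqref{eq:comp}.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Proposition \ref{prop:amp}]
Enlarge $S_0$ so that it is symmetric, generates $\Gamma$ and contains $e$. Fix an integer $s\ge2$ with $s>1/\delta$. As $k\to\infty$ we have $\log D=2\log(1/\eta)+O(\log k)$, and therefore
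$$\frac{\log(2D\eta^{1-1/s})}{\log D}\longrightarrow\frac12+\frac1{2s}<\frac12+\frac\delta2 .$$
Fix $k$ so large that $2D\eta^{1-1/s}\le D^{1/2+\delta/2}$. By Lemma \ref{lem:register},
$$\|\pi(\omega_t)\|\le N^sD^{(1/2+\delta/2)t}\qquad\text{for all }t\ge1\text{ and }\pi\in\cC.$$
Put $w=\omega_t+\check\omega_t+1_{S_0}$. Its mass $M$ is at least $D^{t-1}$, and $\pi(\check\omega_t)=\pi(\omega_t)^*$. For all sufficiently large $t$ we have $M\ge M_0$ and
$$\|\pi(w)\|\le2N^sD^{(1/2+\delta/2)t}+|S_0|\le D^{(1/2+\delta)(t-1)}\le M^{1/2+\delta}.\qedhere$$
\end{proof}

\section{Word balls and convolution powers}\label{sec:balls}

\subsection{The generating set}\label{sec:setup}

Let $\Gamma$, $\cC$, $q$ and $\eps$ be as in Theorem \ref{thm:gen}. By Kesten's theorem \cite{Ke59}, the class $\{\lambda\}$ has a uniform spectral gap. So does $\cC\cup\{\lambda\}$. Indeed, if $S\subset S'$ and $c=|S|/|S'|$, then
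$$\|\pi(u_{S'})\|\le c\|\pi(u_S)\|+1-c,$$
so we may take the union of the two witnessing sets.

Put
$$\delta=\min\Big\{\frac\eps3,\ \frac15\Big(1-\frac1q\Big)\Big\}.$$
Then $\delta<1/12$ and $2\delta<(1-2\delta)(1-1/q)$. Apply Proposition \ref{prop:amp} to $\cC\cup\{\lambda\}$, with $M_0$ so large that
\begin{equation}\label{eq:M}
M^{1-2\delta}\ge2\qquad\text{and}\qquad2M^{2\delta-(1-2\delta)(1-1/q)}\le\tfrac12 .
\end{equation}
Our generating set $A$ is the support of $w$. It can be made to contain any given finite set. Write
$$u=w/M,\qquad K=M^{2\delta}.$$
Then $u$ is a probability measure, and
\begin{equation}\label{eq:gap}
\|\pi(u)\|\le M^{-1/2+\delta}\qquad\text{for all }\pi\in\cC\cup\{\lambda\}.
\end{equation}

\subsection{Growth and domination}

\begin{lem}\label{lem:dom}
For every $n\ge1$:
\begin{enumerate}
\item $M^{1-2\delta}|B_{n-1}|\le|B_n|\le M^n$. In particular, $|B_n|\ge2^n$.
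\item $\sigma_n\le2\beta_n$.
\item $\beta_n\le K\,\beta_{n-1}*u$, and hence $\beta_n\le K^nu^{*n}$.
\end{enumerate}
\end{lem}

\begin{proof}
The upper bound in (1) holds because $|A|\le M$. The lower bound is the usual passage from a spectral gap to vertex expansion. Since $AB_{n-1}=B_n$, we have
$$|B_{n-1}|=\langle\lambda(u)1_{B_{n-1}},1_{B_n}\rangle\le M^{-1/2+\delta}|B_{n-1}|^{1/2}|B_n|^{1/2},$$
and it remains to square and rearrange.

By (1) and \eqref{eq:M}, $|B_{n-1}|\le|B_n|/2$. So $|S_n|\ge|B_n|/2$, which gives (2).

Finally, $B_n=B_{n-1}A$ and $w\ge1_A$, so
$$1_{B_n}\le1_{B_{n-1}}*w=M|B_{n-1}|\,\beta_{n-1}*u .$$
Dividing by $|B_n|$ and using (1) gives (3).
\end{proof}

\subsection{Norm estimates}

\begin{proof}[Proof of Theorem \ref{thm:gen}, parts (1) and (2)]
By Lemma \ref{lem:dom}, $\alpha_n\le2K^nu^{*n}$. For $\rho\in\cC\cup\{\lambda\}$, the bounds \eqref{eq:gap} and $|B_n|\le M^n$ give
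\begin{equation}\label{eq:power}
2K^n\|\rho(u)\|^n\le2M^{-(1/2-3\delta)n}\le2|B_n|^{-1/2+\eps}.
\end{equation}
For $f\in\ell^2(\Gamma)$ we have $|\lambda(\alpha_n)f|\le2K^n\lambda(u)^n|f|$ pointwise. So (1) follows from \eqref{eq:power}.

Now suppose that $\pi\otimes\bar\pi\in\cC$, and let $\xi,\zeta$ be unit vectors for $\pi$. By the Cauchy--Schwarz inequality,
\begin{align*}
|\langle\pi(\alpha_n)\xi,\zeta\rangle|^2
&\le\sum_g\alpha_n(g)|\langle\pi(g)\xi,\zeta\rangle|^2
\le2K^n\sum_gu^{*n}(g)|\langle\pi(g)\xi,\zeta\rangle|^2\\
&=2K^n\big\langle(\pi\otimes\bar\pi)(u)^n(\xi\otimes\bar\xi),\ \zeta\otimes\bar\zeta\big\rangle .
\end{align*}
By \eqref{eq:power} this is at most $2|B_n|^{-1/2+\eps}$. Taking square roots proves (2).
\end{proof}

\section{The maximal inequality}\label{sec:max}

We keep the generating set of \S\ref{sec:setup}, and fix a p.m.p. action with $\pi^0_X\in\cC$. The action need not be ergodic or weakly mixing.

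\subsection{A pointwise majorant}

The next proposition bounds every ball average by one invariant function plus an exponentially small error.

\begin{prop}\label{prop:majorant}
Let $f\in L^q(X)$ be non-negative. There are non-negative functions $f_0,f_1,\dots$ with $\|f_j\|_q\le2^{-j}\|f\|_q$ such that, for every $n\ge1$,
$$\beta_nf\le f_n+K\sum_{j=0}^{n-1}\EE[f_j|\cI]\qquad\text{a.e.}$$
\end{prop}

\begin{proof}
Let $Q\phi=u\phi-\EE[\phi|\cI]$. This operator has norm at most $2$ on $L^1(X)$. By \eqref{eq:gap}, it has norm at most $M^{-1/2+\delta}$ on $L^2(X)$. The Riesz--Thorin theorem and \eqref{eq:M} give
$$K\|Q\|_{L^q\to L^q}\le2M^{2\delta-(1-2\delta)(1-1/q)}\le\tfrac12 .$$
Define
$$f_0=f,\qquad f_{j+1}=K\max\{Qf_j,0\}.$$
Then $\|f_{j+1}\|_q\le\frac12\|f_j\|_q$, and
$$K\,uf_j\le f_{j+1}+K\,\EE[f_j|\cI].$$
Let $0\le j<n$. Since $f_j\ge0$, we may apply Lemma \ref{lem:dom}(3) to it. Averaging operators fix invariant functions, so
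$$\beta_{n-j}f_j\le\beta_{n-j-1}(K\,uf_j)\le\beta_{n-j-1}f_{j+1}+K\,\EE[f_j|\cI].$$
Combine these inequalities for $j=0,\dots,n-1$, and note that $\beta_0f_n=f_n$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:gen}}

\begin{proof}[Proof of Theorem \ref{thm:gen}, parts (3) and (4)]
We show that $C=4(1+K)$ works. Apply Proposition \ref{prop:majorant} to $|f|$, where $f\in L^q(X)$. Since $\alpha_n\le2\beta_n$,
$$\sup_n\alpha_n|f|\le2\sum_{j\ge0}f_j+2K\sum_{j\ge0}\EE[f_j|\cI].$$
The right side has $L^q$ norm at most $C\|f\|_q$. This proves (3) for $p=q$.

For $q<p<\infty$, Jensen's inequality gives $(\alpha_n|f|)^{p/q}\le\alpha_n(|f|^{p/q})$. The case $p=q$, applied to $|f|^{p/q}$, then gives (3) with the constant $C^{q/p}\le C$. The case $p=\infty$ is trivial.

Now assume that the action is ergodic. Since $\sum_j\|f_j\|_q<\infty$, we have $f_n\to0$ a.e. Also $\EE[f_j|\cI]=\int f_j\,dm\le2^{-j}\|f\|_q$. So Proposition \ref{prop:majorant} gives
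\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\alpha_n|f|\le4K\|f\|_q\le C\|f\|_q\qquad\text{a.e.}
\end{equation}

It remains to bound the lower frequency of a set $E$ with $m(E)>0$. By ergodicity, the sets $E_k=\bigcup_{h\in B_k}hE$ increase to a conull set. Fix $k$ with $C\,m(X\setminus E_k)^{1/q}<1/2$, and apply \eqref{eq:limsup} to the indicator of $X\setminus E_k$. We find that for a.e. $x$ and all large $n$, at least half of the elements $g\in B_{n-k}$ satisfy $g^{-1}x\in E_k$.

For each such $g$ choose $h\in B_k$ with $(gh)^{-1}x\in E$. The map $g\mapsto gh$ takes values in $B_n$ and is at most $|B_k|$-to-one. Therefore
$$\beta_n1_E(x)\ge\frac{|B_{n-k}|}{2|B_k||B_n|}\ge\frac1{2|B_k|^2}$$
for all large $n$.
\end{proof}

\section{Pointwise ergodic theorems}\label{sec:ergodic}

\subsection{From norm decay to pointwise convergence}

The following argument is standard; compare \cite{MNS00,GN10}.

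\begin{lem}\label{lem:pointwise}
Let $(X,m)$ be a $\sigma$-finite measure space, let $\theta_0>0$, and let $b_n\ge2^n$ for $n\ge1$. Let $T_n$ be linear operators with norm at most $2$ on $L^1(X)$ and on $L^\infty(X)$, and with norm at most $2b_n^{-\theta_0}$ on $L^2(X)$.
\begin{enumerate}
\item If $1<p<\infty$ and $\theta<2\theta_0\min\{\frac1p,1-\frac1p\}$, then there is a constant $C'$ such that
$$\Big\|\sum_nb_n^\theta|T_nf|\Big\|_p\le C'\|f\|_p\qquad\text{for all }f\in L^p(X).$$
In particular, $b_n^\theta T_nf\to0$ a.e.
\item If $m(X)=1$ and $f\in L\log L(X)$, then $\sum_n\|T_nf\|_1<\infty$. In particular, $T_nf\to0$ a.e.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta_p=2\theta_0\min\{\frac1p,1-\frac1p\}$. By the Riesz--Thorin theorem, $T_n$ has norm at most $2b_n^{-\theta_p}$ on $L^p(X)$. So (1) holds with $C'=2\sum_n2^{-(\theta_p-\theta)n}$.

For (2), put $t_n=2^{\theta_0n/2}$. Use the $L^2$ bound for $f1_{\{|f|\le t_n\}}$ and the $L^1$ bound for $f1_{\{|f|>t_n\}}$. This gives
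$$\|T_nf\|_1\le2\cdot2^{-\theta_0n/2}+2\int_{\{|f|>t_n\}}|f|\,dm .$$
The number of $n\ge1$ with $t_n<|f(x)|$ is at most $(2/\theta_0)\log_2^+|f(x)|$. So the right side is summable in $n$.
\end{proof}

\subsection{Non-amenable groups}

\begin{proof}[Proof of Theorem \ref{thm:NA}]
Apply Theorem \ref{thm:gen} with $\cC=\{\lambda\}$ and $q=2$. This gives (1). For (2), apply Lemma \ref{lem:pointwise}(1) on $\Gamma$ with counting measure, taking $T_nf=\alpha_n*f$, $b_n=|B_n|$, $\theta_0=\frac12-\eps$ and $\theta=0$.

In a tempered action, weak containment gives $\|\pi^0_X(\alpha_n)\|\le\|\lambda(\alpha_n)\|$. So Lemma \ref{lem:pointwise} applies to $T_nf=\alpha_nf-\int f\,dm$, and yields (3).
\end{proof}

More generally, take any ergodic action for which $\pi^0_X\otimes\overline{\pi^0_X}$ has a spectral gap. Theorem \ref{thm:gen}(2) and Lemma \ref{lem:pointwise} give the conclusion of Theorem \ref{thm:NA}(3) for this action, with a generating set that depends on the gap.

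\subsection{Kazhdan groups}

We use three classical facts. For the first two see \cite{BHV08}; the third is due to Wang \cite{Wa75}.
\begin{enumerate}
\item[(a)] An infinite countable group with property (T) is finitely generated and non-amenable. Its unitary representations without non-zero invariant vectors form a class with a uniform spectral gap.
\item[(b)] If a unitary representation $\pi$ has no non-zero finite-dimensional subrepresentation, then $\pi\otimes\bar\pi$ has no non-zero invariant vector.
\item[(c)] A countable group with property (T) has only finitely many irreducible unitary representations of each finite dimension, up to equivalence.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Apply Theorem \ref{thm:gen} to the class $\cC$ of all unitary representations without non-zero invariant vectors. This is allowed by (a). We have $\pi^0_X\in\cC$ for every p.m.p. action, so (1) is Theorem \ref{thm:gen}(3).

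Let $\pi$ be the Koopman representation on the orthogonal complement of $L^2(X,\cK)$. It has no non-zero finite-dimensional subrepresentation, so $\pi\otimes\bar\pi\in\cC$ by (b). By Theorem \ref{thm:gen}(2), the operator
$$T_nf=\alpha_n\big(f-\EE[f|\cK]\big)$$
has norm at most $2|B_n|^{-1/4+\eps}$ on $L^2(X)$. Its norm on $L^1(X)$ and on $L^\infty(X)$ is at most $2$. Lemma \ref{lem:pointwise}, with $\theta_0=\frac14-\eps$, gives the rest of (2).

We turn to (3). By (c) and a diagonal argument, the given sequence of radii has a subsequence along which $\rho(\alpha_n)$ converges for every finite-dimensional unitary representation $\rho$. Consider any p.m.p. action, and let $n$ run through this subsequence.

If $f$ lies in a finite-dimensional invariant subspace of $L^2(X)$, then the coordinates of $\alpha_nf$ in a basis of that subspace converge. So $\alpha_nf$ converges a.e. If $f\in L^2(X)$ is orthogonal to $L^2(X,\cK)$, then $\alpha_nf\to0$ a.e. by (2). These two kinds of function span a dense subspace of $L^2(X)$, hence of $L^q(X)$. By the maximal inequality (1), the functions for which $\alpha_nf$ converges a.e. form a closed subspace of $L^q(X)$. So convergence holds for all $f\in L^q(X)$.

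Suppose that $\rho(\alpha_n)\to0$ for every non-trivial irreducible finite-dimensional $\rho$. The same argument then applies to the full sequence, and on the dense subspace the limit is $\EE[f|\cI]$. By (1), the limit is $\EE[f|\cI]$ for all $f\in L^q(X)$.

Conversely, suppose that $\{\alpha_n\}$ is pointwise ergodic, and let $\rho$ be non-trivial, irreducible and finite-dimensional. The action of $\Gamma$ by left translations on the compact group $\overline{\rho(\Gamma)}$ is ergodic. The matrix coefficients of $\rho$ are bounded functions of mean zero on this group. Their averages tend to zero a.e., which forces $\rho(\alpha_n)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:T}]
In a weakly mixing action, $\EE[f|\cK]=\int f\,dm$. If $\Gamma$ has no non-trivial finite-dimensional unitary representation, then $\EE[f|\cK]=\EE[f|\cI]$ in every action. In both cases $\alpha_n$ fixes $\EE[f|\cK]$, so the conclusions follow from Theorem \ref{thm:T}(2).

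Finally, finitely generated linear groups are residually finite, by Mal'cev's theorem. So an infinite finitely generated simple group has no non-trivial finite-dimensional representation.
\end{proof}

\subsection{Dependence on the generating set}\label{sec:example}

Let $\Lambda$ be an infinite countable Kazhdan group. Apply Proposition \ref{prop:amp} to its regular representation, with $\delta=1/8$ and $M_0=4$, and let $A$ be the support of $w$. The proof of Lemma \ref{lem:dom}(1) shows that the balls of $(\Lambda,A)$ satisfy $M^{3/4}|B_{n-1}|\le|B_n|\le M^n$.

The group $\Gamma=\Lambda\times\Lambda$ has property (T). Give it the generating set $(A^2\times\{e\})\cup(\{e\}\times A)$, and denote its balls by $B'_n$ and its ball averages by $\beta'_n$. Sorting elements by the length of their second coordinate, we get
$$|B'_n|\le\sum_{j=0}^n|B_j|\,|B_{2(n-j)}|\le|B_{2n}|\sum_{j\ge0}M^jM^{-3j/2}\le2|B_{2n}| .$$
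Since $B'_n\supset B_{2n}\times\{e\}$, at least half of $B'_n$ lies in $\Lambda\times\{e\}$.

Let $\Gamma$ act through its second factor on the Bernoulli shift $\{-1,1\}^\Lambda$ with the uniform product measure. This action is weakly mixing. The function $f(x)=x(e)$ has mean zero, and its translates under $\Lambda$ are orthonormal. Hence $\langle\beta'_nf,f\rangle\ge1/2$ for every $n$, and the mean ergodic theorem fails for this word metric.

\end{document}
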